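\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\T}{\mathcal T}
\newcommand{\dd}{\mathbf d}
\newcommand{\ex}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\bp}{\overline\pi}
\title{The first $k$-regular subgraph appears with the $k$-core}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that for every $k\ge4$ the threshold for a $k$-regular subgraph in $\G(n,c/n)$ equals the threshold for a nonempty $k$-core. This confirms a prediction of Pretti and Weigt and disproves a conjecture of Bollob\'as, Kim and Verstra\"ete. For large $k$ we show more. Asymptotically almost surely the random graph process acquires a $k$-regular subgraph and a $k$-core in the same step. At that moment the smallest $k$-regular subgraph misses a fraction of order $(\log k)/k$ of the core, and the largest misses a fraction $e^{o(k)}/k!$.
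\end{abstract}

\noindent AMS 2020 Mathematics subject classification: 05C80

\section{Introduction}

Let $\G(n,p)$ be the binomial random graph on $[n]$, and fix $k\ge3$. The $k$-core of a graph is its largest subgraph of minimum degree at least $k$, so it contains every $k$-regular subgraph. Pittel, Spencer and Wormald~\cite{PSW} found the constant $c_k$ at which a nonempty $k$-core emerges in $\G(n,c/n)$. Letzter~\cite{L} showed that containing a $k$-regular subgraph has a sharp threshold $p^*(n,k)$. Do the two thresholds agree? Bollob\'as, Kim and Verstra\"ete~\cite{BKV} proved that they differ for $k=3$ and conjectured that they differ for all $k\ge4$. Using the nonrigorous cavity method, Pretti and Weigt~\cite{PW} predicted that they agree for all $k\ge4$.

For large $k$, the upper bound on $\limsup np^*(n,k)$ was lowered to $c_{k+2}$ by Pra\l at, Verstra\"ete and Wormald~\cite{PVW}, and to $c_{k+1}$ by Chan and Molloy~\cite{CM}. Anastos~\cite{An} obtained the bound $c_{k+1}$ for every $k$. The best bound for large $k$ is $c_k+e^{-k/300}$, due to Mitsche, Molloy and Pra\l at~\cite{MMP}, whose subgraph misses $e^{-\Theta(k)}n$ vertices of the core.

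Let $(G_m)$ be the random graph process on $[n]$, in which the edges arrive one by one in uniformly random order. Let $\tau_k$ be the first $m$ at which $G_m$ has a nonempty $k$-core, and let $m_k\ge\tau_k$ be the first $m$ at which it has a $k$-regular subgraph. Gao~\cite{G} proved for large $k$ that, asymptotically almost surely (a.a.s.), each $k$-regular subgraph of $G_{m_k}$ misses a fraction between $\sigma_k$ and $\eps_k$ of the $k$-core. Here $\sigma_k>0$ and $\eps_k\to0$ as $k\to\infty$, with no rates given.

In this paper we prove that $np^*(n,k)\to c_k$ for every $k\ge4$. By~\cite{BKV} this range of $k$ is best possible. For large $k$ we prove that a.a.s.\ $m_k=\tau_k$, and we obtain the sharp form of Gao's theorem: the optimal $\eps_k$ has order $(\log k)/k$, and the optimal $\sigma_k$ is $e^{o(k)}/k!$. We do not prove $m_k=\tau_k$ for small $k\ge4$, where our result is $m_k=\tau_k+o(n)$, and we do not find the constant factor in $\eps_k$.

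The core has no $k$-factor, because some vertices have more than $k$ neighbours of degree $k$; see~\cite{G}. In~\cite{MMP} such obstructions are stripped away before Tutte's theorem is applied. At $c_k$ this stripping can destroy the whole core. We also finish with Tutte's theorem, but choose the discarded vertices differently. For the threshold we use a propagation algorithm in the spirit of Karp and Sipser~\cite{KS} and Anastos~\cite{An}. It succeeds with probability bounded away from zero, and the sharp threshold does the rest, a scheme familiar from random satisfiability~\cite{Ac}. For the hitting time we solve a sparse constraint problem around the obstructions. Our analysis of cores uses the method of Janson and Luczak~\cite{JL}.

\section{Main Results}\label{s:res}

Asymptotics refer to $n\to\infty$ with $k$ fixed, and the constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on $k$ and other fixed parameters. We write $o_k(\cdot)$ for asymptotics as $k\to\infty$, and $C$ for absolute constants that may change from line to line. Inessential roundings are omitted. We write $e(X)$ for the number of edges inside $X$, $e(X,Y)$ for the number between $X$ and $Y$, and $d_X(v)$ for the number from $v$ to $X$. For a function $g$ on the vertices, $g(X)=\sum_{v\in X}g(v)$.

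Let $\pi_j(x)=e^{-x}x^j/j!$, $f_j=\sum_{i\ge j}\pi_i$ and $h_k(x)=x/f_{k-1}(x)$. Note that $f_j'=\pi_{j-1}$. The sign of $h_k'$ is that of $f_{k-1}(x)-xf'_{k-1}(x)$. This function vanishes at $0$, and its derivative is negative on $(0,k-2)$ and positive on $(k-2,\infty)$. So $h_k$ decreases up to a point $\mu_k>k-2$ and then increases, and $h_k''(\mu_k)>0$. We have $c_k=h_k(\mu_k)$ and
\begin{equation}\label{e:crit}
f_{k-1}(\mu_k)=(k-1)\pi_{k-1}(\mu_k),\qquad f_{k-1}(\mu)>(k-1)\pi_{k-1}(\mu)\quad(\mu>\mu_k).
\end{equation}
Both $\mu_k$ and $c_k$ are $k+(1+o_k(1))\sqrt{k\log k}$, and $f_k(\mu_k)=1-o_k(1)$; see~\cite[Section 2]{G}.

Call a degree sequence $\dd$ \emph{$\mu$-typical} if all degrees are at least $k$, there are $n\pi_j(\mu)+O(n^{5/6})$ vertices of degree $j$ uniformly in $j\ge k$, and $\sum_v2^{d(v)}=O(n)$. In particular all degrees are $O(\log n)$. Let $\HH(\dd)$ be the uniformly random simple graph with degree sequence $\dd$. Given its degree sequence $\dd$, the $k$-core of $G_m$ or of $\G(n,p)$ is distributed as $\HH(\dd)$. We prove three results about random cores.

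\begin{thm}\label{t:exist}
Let $k\ge4$, let $\mu>\mu_k$ be sufficiently close to $\mu_k$, and let $\dd$ be $\mu$-typical. Then $\HH(\dd)$ has a $k$-regular subgraph with probability $\Omega(1)$.
\end{thm}

\begin{thm}\label{t:large}
Let $k$ be large and let $\dd$ be $\mu_k$-typical. Then a.a.s.\ every subgraph of $\HH(\dd)$ with minimum degree at least $k$ and more than $k^{-3}n$ vertices misses at most $Cn(\log k)/k$ vertices.
\end{thm}

\begin{thm}\label{t:hit}
Let $k$ be large and let $K$ be the $k$-core of $G_{\tau_k}$. There is $\beta_k=e^{o_k(k)}/k!$ such that a.a.s.\ $K$ has a $k$-regular subgraph on exactly $|K|-j$ vertices whenever $\beta_kn\le j\le n(\log k)/(500k)$ and $k(|K|-j)$ is even.
\end{thm}

To apply them we need the following description of the core. Put $m^\pm=(c_k\pm n^{-1/3})n/2$.

\begin{thm}[Pittel, Spencer and Wormald~\cite{PSW}]\label{t:PSW}
Let $k\ge3$. A.a.s.\ $m^-\le\tau_k\le m^+$. If $\mu>\mu_k$ and $c=h_k(\mu)$, then a.a.s.\ the $k$-core of $\G(n,c/n)$ has $f_k(\mu)n+o(n)$ vertices.
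\end{thm}

\begin{lemma}\label{l:core}
If $\mu>\mu_k$ and $c=h_k(\mu)<3k$, then a.a.s.\ the $k$-core of $\G(n,c/n)$ has a $\mu$-typical degree sequence. A.a.s., for all $m\in[m^-,m^+]$, the $k$-core of $G_m$ is empty or has a $\mu_k$-typical degree sequence.
\end{lemma}

Our main theorems are the following.

\begin{thm}\label{t:main1}
For every $k\ge4$ and every fixed $c>c_k$, a.a.s.\ $\G(n,c/n)$ has a $k$-regular subgraph. Consequently $np^*(n,k)\to c_k$, and a.a.s.\ $m_k=\tau_k+o(n)$.
\end{thm}

\begin{thm}\label{t:main2}
For all sufficiently large $k$, a.a.s.\ $m_k=\tau_k$. Let $K$ be the $k$-core of $G_{m_k}$, and let the largest and smallest $k$-regular subgraphs of $G_{m_k}$ have $(1-\sigma)|K|$ and $(1-\eps)|K|$ vertices. Then a.a.s.
\[
\frac1{3(k+2)!}\le\sigma\le\frac{e^{o_k(k)}}{k!},\qquad \frac{\log k}{600k}\le\eps\le\frac{C\log k}{k}.
\]
\end{thm}

We use three standard tools. First, $\HH(\dd)$ is the configuration model (a uniform pairing of $M=\sum_v d(v)$ half-edges) conditioned to be simple, and this event has probability $\Omega(1)$ when $\sum_v d(v)^2=O(M)$~\cite{J}. Second, for $\mu$-typical $\dd$, the graph $\HH(\dd)$ converges locally in probability to a Galton--Watson tree $\T$~\cite[Chapter 4]{H}. Its root has $j\ge k$ children with probability $\pi_j(\mu)/f_k(\mu)$, and any other vertex has $j\ge k-1$ children with probability $\pi_j(\mu)/f_{k-1}(\mu)$.

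The third tool is Tutte's theorem~\cite{T}. Suppose the degrees of a graph $F$ are $g+s$, where $g$ and $s$ are nonnegative integer functions. For disjoint vertex sets $S,T$ put
\[
\delta(S,T)=s(S)+g(T)-e(S,T)-q(S,T),
\]
where $q(S,T)$ counts the components $Q$ of $F-S-T$ with $s(Q)+e(Q,T)$ odd. Then $F$ has an $s$-factor, or equivalently a $g$-factor, if and only if $\delta(S,T)\ge0$ for all $S,T$. Moreover $\delta(S,T)\equiv s(V(F))\pmod 2$.

The \emph{slack} of a vertex of a core is $s(v)=d(v)-k$. Let $L_t$ be the set of vertices of slack at most $t$, and call the vertices of $W=L_0$ \emph{tight}. For large $k$ and $\mu_k$-typical $\dd$, \eqref{e:crit} gives
\begin{equation}\label{e:deg}
M=(1+o_k(1))kn,\quad \frac{k|W|}M=\frac1{k-1}+O(n^{-1/7}),\quad |L_t|=(1+o_k(1))\frac{(t+1)n}k
\end{equation}
for integers $0\le t\le k^{0.4}$. Also $\sum_ve^{d(v)/k}\le4n$, so the $i$th largest degree satisfies
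\begin{equation}\label{e:di}
d_{(i)}\le k\log(4n/i).
\end{equation}

Theorems~\ref{t:exist}, \ref{t:large} and~\ref{t:hit} are proved in Sections~\ref{s:exist}, \ref{s:large} and~\ref{s:hit}. Lemma~\ref{l:core} and the main theorems are proved in Section~\ref{s:main}.

\section{Proof of Theorem~\ref{t:exist}}\label{s:exist}

In this section $\pi=\pi_{k-1}$ and $c=h_k(\mu)$. For $0\le x<y$ put
\[
z=y-x,\qquad \bp=\frac{f_k(y)-f_k(x)}z,\qquad p_{g,s}=\pi_{k-g}(x)\pi_{g+s}(z)\quad(1\le g\le k,\ s\ge1).
\]
Thus $\bp$ is the mean of $\pi$ on $[x,y]$. Since sums of independent Poisson variables are Poisson,
\begin{equation}\label{e:sums}
\sum_{g,s}(g+s)p_{g,s}=z^2\bp,\quad \sum_ss(s+1)p_{1,s}=z^2\pi(x),\quad \sum_gg(g+1)p_{g,1}=z^2\pi(y).
\end{equation}
The term $g=k$ of the last sum is $z^2\pi(y)(z/y)^{k-1}$. Define
\[
\kappa=(k-1)(1-c\bp),\qquad \theta=c\sqrt{\pi(x)\pi(y)\big(1-(z/y)^{k-1}\big)}.
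\]
At $(x,y)=(0,\mu)$ we have $\kappa=(k-1)\pi(\mu)/f_{k-1}(\mu)\in(0,1)$. We need two lemmas, proved in Sections~\ref{s:ode} and~\ref{s:resid}.

\begin{lemma}\label{l:ode}
Let $k\ge4$ and let $\mu>\mu_k$ be sufficiently close to $\mu_k$. The solution of
\begin{equation}\label{e:ode}
y'(x)=-\frac{c\,\pi(x)}{1-\kappa},\qquad y(0)=\mu,
\end{equation}
exists on an interval $[0,x^*]$, satisfies $y>x$ and $\kappa+\theta<1$ throughout, and has $\kappa<0$ at $x^*$.
\end{lemma}

\begin{lemma}\label{l:resid}
Let $(x,y)$ lie in a fixed compact subset of $\{0<x<y\}$. Suppose each vertex has a state $(g,s)$ with $1\le g\le k$ and $s\ge1$, and has degree $g+s$. Suppose that $np_{g,s}+o(n)$ vertices have state $(g,s)$, that $\sum_v2^{d(v)}=O(n)$, and that $\sum_v g(v)$ and $\sum_v s(v)$ are even. Then with probability $\Omega(1)$ the configuration is simple and has a $g$-factor.
\end{lemma}

\paragraph{The algorithm.}
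We expose the configuration and label its edges $1$ (kept) or $0$ (dropped). Each vertex is open or closed. An open vertex in \emph{state} $(g,s)$ has $g+s$ unlabelled half-edges, of which $g$ should get label $1$. Initially each $v$ is open, in state $(k,s(v))$. An open vertex will always have $g,s\ge1$ or be in state $(k,0)$. In the latter case we call it tight; it has no kept edge, so it can still be discarded.

Labelled half-edges wait in a queue to be paired. To \emph{hit} a half-edge of an open vertex $v$ with label $\ell$ is to give it that label and act as follows.
\begin{itemize}
\item If $v$ is tight, close it and queue its other $k-1$ half-edges with label $\ell$. If $\ell=0$, then $v$ is \emph{discarded}.
\item Otherwise decrease $g$ by one if $\ell=1$, and $s$ by one if $\ell=0$. If now $g=0$, close $v$ and queue its unlabelled half-edges with label $0$. If now $s=0$ and $g<k$, close $v$ and queue them with label $1$.
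\end{itemize}
An \emph{$\ell$-step} removes a half-edge with label $\ell$ from the queue and draws its partner uniformly from the other unpaired half-edges. If the partner is unlabelled, it is hit with label $\ell$. Otherwise it leaves the queue, and we speak of a \emph{collision}. A \emph{round} closes a tight vertex, queues its half-edges with label $1$, and performs steps until the queue is empty. We run rounds until no open tight vertex remains.

\paragraph{Two estimates.}
Let $m$ be the number of unpaired half-edges, and $N_{g,s}$ the number of open vertices in state $(g,s)$, where $g,s\ge1$. Start from $(x,y)=(0,\mu)$. When a random half-edge is drawn for label $1$, increase $x$ by $z/m$. When one is drawn for label $0$, decrease $y$ by $z/m$. Fix $\eps>0$.

\smallskip\noindent
(A) \emph{A.a.s., for as long as $m\ge\eps n$, we have $\sum_{g,s}(g+s)^2|N_{g,s}-np_{g,s}|=o(n)$.}

Indeed, up to $O(1/n)$, the expected change of $N_{g,s}$ in a draw is
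\[
\frac{(g+s+1)N_{g+1,s}-(g+s)N_{g,s}}m\quad\text{or}\quad\frac{(g+s+1)N_{g,s+1}-(g+s)N_{g,s}}m,
\]
for label $1$ or $0$ respectively. Differentiation shows that $p_{g,s}$ obeys the same equations:
\[
z\,\partial_xp_{g,s}=(g+s+1)p_{g+1,s}-(g+s)p_{g,s},\qquad -z\,\partial_yp_{g,s}=(g+s+1)p_{g,s+1}-(g+s)p_{g,s},
\]
with $p_{k+1,s}=0$. The equations are linear and $g+s$ never increases, so the vertices of each initial state obey a finite linear system. By Azuma's and Gronwall's inequalities, their counts stay within $o(n)$ of the solution of this system driven by the same sequence of labels. Now sum over the initial states. Large degrees contribute negligibly because $\sum_v2^{d(v)}=O(n)$.

\smallskip\noindent
(B) \emph{Consider the $2\times2$ matrix of the expected numbers of half-edges of each label queued in a step of each label. Suppose a round starts when $m\ge\eps n$ and this matrix has spectral radius at most $1-\eps$. Cut the round off after $\log^2n$ steps. Then its length, and the total degree of the vertices it touches, have uniform exponential tails.}

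Indeed, the matrix changes by $o(1)$ during these steps, so a suitably weighted queue length has negative drift. The degree of the vertex met in a step has a bounded exponential moment, again because $\sum_v2^{d(v)}=O(n)$.

\paragraph{The trajectory.}
Initially $m=n\mu^2/c+o(n)$. A step lowers $m$ by $2$ and multiplies $z$ by $1-1/m$, so $m=nz^2/c+o(n)$. Stop the algorithm if $(x,y)$ leaves a small fixed neighbourhood of the curve in Lemma~\ref{l:ode}, if $x$ reaches $x^*$, if (A) fails, or if a round exceeds $\log^2n$ steps. Until then the queue has size $O(\log^3n)$. By~\eqref{e:sums}, the number $\nu$ of open tight vertices satisfies $k\nu=m-nz^2\bp+o(n)$, that is,
\begin{equation}\label{e:nu}
k(k-1)\nu/m=\kappa+o(1).
\end{equation}
In expectation, and up to $o(1)$, a $1$-step therefore queues $\kappa$ ones and $c\pi(x)$ zeros. A $0$-step queues $\kappa$ zeros and $c\pi(y)(1-(z/y)^{k-1})$ ones. The spectral radius is $\kappa+\theta+o(1)$, so (B) applies. A.a.s.\ no round is too long and there are $o(n)$ collisions.

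In any interval of steps, the number of $0$-steps then equals the number of zeros queued, up to $o(n)$. Azuma's inequality gives, a.a.s.\ uniformly over all intervals,
\[
\sum_{0\text{-steps}}(1-\kappa)=\sum_{1\text{-steps}}c\pi(x)+o(n).
\]
Each step moves $x$ or $y$ by $(c+o(1))/(nz)$ and changes $z$ and $\kappa$ by $O(1/n)$. Summation by parts yields $y=\mu-\int c\pi(x)(1-\kappa)^{-1}dx+o(1)$ along the trajectory. By Gronwall's inequality, the trajectory is within $o(1)$ of the solution of~\eqref{e:ode}. It cannot reach $x^*$, since $\kappa\ge-o(1)$ by~\eqref{e:nu}. So a.a.s.\ the algorithm is never stopped, and it ends with $\nu=0$. At that time $\kappa=o(1)$, so $x$ is bounded away from $0$.

\paragraph{Conclusion.}
Call a round \emph{clean} if none of its steps lands on a vertex already touched in that round, the starting vertex included. By (B), a round is unclean with conditional probability $O(1/n)$. There are at most $n$ rounds, so with probability $\Omega(1)$ all are clean and the algorithm ends as described. In that case there are no collisions, and each closed vertex has $k$ or $0$ kept edges. No exposed edge is a loop or a multiple edge, since all edges between two vertices are exposed in the round in which the first of them is closed.

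Suppose the sum of $g$ over the open vertices is odd. This sum has the parity of $k$ times the number of undiscarded vertices, so $k$ is odd. Discard one of the $\Omega(n)$ vertices in state $(k,1)$ and drop its $k+1$ unexposed edges. With probability $\Omega(1)$ they lead to distinct other vertices with $s\ge2$, and then the parity is corrected and nothing else happens.

The unexposed half-edges are paired uniformly, and Lemma~\ref{l:resid} applies to them. The $g$-factor and the kept edges form a $k$-regular subgraph. So with probability $\Omega(1)$ the configuration is simple and has a $k$-regular subgraph. This proves Theorem~\ref{t:exist}.\qed

\subsection{Proof of Lemma~\ref{l:ode}}\label{s:ode}

Put $Y=\mu-y$, $b=c\max\pi=c\pi(k-1)$ and $\gamma=(k-1)b-(k-2)$. We have $cf_k(y)\ge cf_k(\mu)-bY$, and $(k-1)cf_k(\mu)>(k-2)\mu$ because $\kappa<1$ at $(0,\mu)$. Hence
\[
(1-\kappa)z>(k-2)x-\gamma Y-(k-1)cf_k(x).
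\]
So, for $\alpha>0$, the inequality $1-\kappa>\alpha x$ holds whenever $z>0$ and
\begin{equation}\label{e:bar}
(k-1)cf_k(x)+(\gamma-\alpha x)Y\le(k-2-\alpha\mu)x+\alpha x^2.
\end{equation}
As long as $1-\kappa>\alpha x$, integrating~\eqref{e:ode} gives
\begin{equation}\label{e:Y}
0\le Y\le\frac{c}{\alpha(k-1)}f_{k-1}(x).
\end{equation}
By continuity, $1-\kappa>\alpha x$ holds on any initial interval on which~\eqref{e:Y} implies~\eqref{e:bar} and $z>0$. We shall use that $\pi_j(x)/x^2$ and $f_j(x)/x^2$ increase on $(0,2]$ for $j\ge4$. The strict bounds on $\mu$ and $c$ below hold at $\mu=\mu_k$, and hence nearby.

\paragraph{The case $k\ge5$.}
Consider the series
\[
\frac{f_{k-1}(t)}{\pi(t)}=\sum_{i\ge0}\frac{t^i}{k(k+1)\cdots(k+i-1)}.
\]
At $t=\frac32(k-1)$ its first $k-1$ terms are at least $1$, by the AM--GM inequality. So $\mu<\frac32(k-1)$ by~\eqref{e:crit}. Also $c_k\le h_k(k-1)<2(k-1)$, so $b<0.8\sqrt{k-1}$ by Stirling's formula. For $k=5$, taking $t=5$ gives the better bounds $\mu<5$, $c<7$ and $b<1.368$.

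Take $\alpha=1/2$ and $x\le2$. Then~\eqref{e:Y} gives $Y\le4f_4(2)<1$, so $z>0$. The left side of~\eqref{e:bar} is at most $R_kx^2/4$, where
\[
R_k=(k-1)cf_k(2)+\frac{2c\gamma}{k-1}f_{k-1}(2).
\]
The bounds above give $R_5<2.72$ and $R_6<1.88$. For $k\ge6$ the bound on $R_k$ decreases with $k$, since $f_{j+1}(2)\le2f_j(2)/(j+1)$. The right side of~\eqref{e:bar} is at least $3x^2/4$ for $k=5$ and at least $x^2/2$ for $k\ge6$. Hence $1-\kappa>x/2$ on $[0,2]$. Finally $\theta^2\le bc\,\pi(2)x^2/4$, and $bc\,\pi(2)$ is less than $0.87$ for $k=5$ and less than $0.65$ for $k\ge6$. So $\theta\le x/2$, and $x^*=2$ works.

\paragraph{The case $k=4$.}
Here $3.3836<\mu<3.3837$ and $5.1494<c<5.15$, so $b<1.154$ and $\gamma<1.462$. First take $\alpha=0.59$ and $x\le1.3$. Then~\eqref{e:Y} gives $Y\le2.91f_3(x)$, so $y>2.967$. Use $f_3=\pi_3+f_4$, $xf_3(x)\ge4f_4(x)$ and $\pi_3(x)\le x^2/(6e)$. The left side of~\eqref{e:bar} is then at most
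\[
4.26\,\pi_3(x)+12.85f_4(x)\le\Big(\frac{4.26}{6e}+\frac{12.85f_4(1.3)}{1.69}\Big)x^2\le0.59x^2.
\]
As $\alpha\mu<2$, we get $1-\kappa>0.59x$ on $[0,1.3]$. On this interval
\[
\theta^2\le\frac{bc}{6e}\Big(1-\Big(1-\frac{1.3}{2.967}\Big)^3\Big)x^2\le0.31x^2\le(0.59x)^2.
\]

On $[1.3,1.85]$ let $\eta$ and $\beta$ be the piecewise linear functions with the values below. The last four rows are evaluations of $f_4$ and of $1-\kappa=3c\bp-2$, rounded down.
\[
\begin{array}{l|lll}
x&1.3&1.6&1.85\\\hline
\eta(x)&2.967&2.752&2.548\\
\beta(x)&0.800&0.925&1.005\\\hline
f_4(x)&0.043095&0.078813&0.116874\\
f_4(\eta(x))&0.345375&0.297403&0.252732\\
1-\kappa\text{ at }y=\eta(x)&0.801&0.931&1.006\\
1-\kappa\text{ at }y=3.4&0.93&1.11&1.23
\end{array}
\]
The function $\pi_3$ is concave on $[3-\sqrt3,3+\sqrt3]$. So $\bp=\int_0^1\pi_3((1-t)x+ty)\,dt$ is jointly concave on the two quadrilaterals that make up the region $\eta(x)\le y\le3.4$. The table shows that $1-\kappa>\beta(x)$ at their corners, and therefore on the whole region.

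While the solution stays in this region, $-y'<c\pi/\beta$. On each piece $[x_1,x_2]$, the function $\pi$ increases, while $1/\beta$ decreases and is convex. Chebyshev's integral inequality gives
\[
\int_{x_1}^{x_2}\frac{c\pi}\beta\le c\big(f_4(x_2)-f_4(x_1)\big)\cdot\frac12\Big(\frac1{\beta(x_1)}+\frac1{\beta(x_2)}\Big).
\]
This is less than $0.215$ on the first piece and less than $0.204$ on the second, and these are the decrements of $\eta$. Moreover $\pi/\beta$ increases, as $\pi'/\pi=3/x-1>0.6>\beta'/\beta$. So its integral lies below its chord on each piece. Hence $y>\eta(x)$ and $1-\kappa>\beta(x)$ on all of $[1.3,1.85]$.

Finally $\theta\le\sqrt{1.154\cdot5.15\,\pi_3(x)}$. This function is concave on the interval, and its tangent at $1.65$ lies below $0.301+0.379x$, which is less than $\beta(x)$. As $\beta(1.85)>1$, we may take $x^*=1.85$.\qed

\subsection{Proof of Lemma~\ref{l:resid}}\label{s:resid}

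Let $F$ be the configuration, with $M$ half-edges. It has minimum degree $2$, and $\Omega(n)$ vertices of degree at least $3$. Since $\pi$ is strictly log-concave,
\begin{equation}\label{e:lc}
\pi(x)\pi(y)<\bp^{\,2}\qquad\text{for all }0<x<y.
\end{equation}

Suppress the vertices of degree $2$ one at a time. Each suppression meets a loop with probability $O(1/n)$, and otherwise leaves a uniform pairing. With probability $\Omega(1)$ no loop is met and the final configuration is simple. Then $F$ is simple and no component of $F$ is a cycle. It therefore suffices to show that a.a.s., if $F$ has these two properties, it has a $g$-factor.

\paragraph{Step 1: nearly correct labellings.}
The \emph{defect} of a labelling of $E(F)$ by $0$ and $1$ is the sum over $v$ of the absolute difference between $g(v)$ and the number of ones at $v$. We claim that for each $\eta>0$ there is $\eta'>0$ such that the following holds a.a.s.\ for each fixed $\eps>0$.
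\begin{quote}
Given any $\eta n$ half-edges, each with a desired label, some labelling of defect at most $2\eps n$ gives the desired label to at least $\eta'n$ of them.
\end{quote}
Run the algorithm above from the given $(x,y)$, with two changes. First, a vertex that reaches $s=0$ is always closed and its remaining half-edges are queued with label $1$, so there are no tight vertices. Second, a round begins by drawing a uniformly random unpaired half-edge, hitting it with a uniformly random label, and queueing it with that label.

Estimate (A) holds as before, so $m=nz^2\bp+o(n)$ while the queue is short. Up to $o(1)$, the matrix in (B) has zero diagonal and off-diagonal entries $\pi(x)/\bp$ and $\pi(y)/\bp$. While $m\ge\eps n$, the point $(x,y)$ stays in a compact subset of $\{0<x<y\}$. So (B) applies, by~\eqref{e:lc}. A.a.s.\ we reach $m\le\eps n$ after $o(n)$ collisions, and any completion of the labelling has defect at most $2\eps n$.

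By (B), a.a.s.\ at least $\eta''n$ rounds start before $\eta n/2$ half-edges are paired, where $\eta''>0$ does not depend on $\eps$. For almost every $F$, these conclusions hold with probability $1-o(1)$ over the choices made by the algorithm on $F$. Fix such an $F$ and the $\eta n$ half-edges. Each of these early rounds starts by giving one of them its desired label with conditional probability at least $\eta n/(4M)$. The claim follows.

\paragraph{Step 2: a barrier is small.}
Suppose $F$ has no $g$-factor. Among the pairs with $\delta(S,T)\le-2$, choose one with $S\cup T$ maximal. Then no component $Q$ of $F-S-T$ is bipartite. Otherwise we could add one class of $Q$ to $S$ and the other to $T$, in two ways. The two resulting changes of $s(S)+g(T)-e(S,T)$ sum to
\[
s(Q)+g(Q)-e(Q,S\cup T)-2e(Q)=0,
\]
and $q$ drops by at most one. So one way raises $\delta$ by at most $1$. By parity it does not raise $\delta$, contradicting maximality.

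Thus every component contains a cycle. The expected number of cycles of each fixed length is $O(1)$, so a.a.s.\ $q(S,T)=o(n)$.

Let the desired label be $0$ for half-edges at $S$ that do not lead to $T$, and $1$ for half-edges at $T$ that do not lead to $S$. Suppose a labelling of defect $\Delta$ meets $j$ of these desires. Counting the zeros at $S$ and the ones at $T$ gives $s(S)+g(T)\ge e(S,T)+j-\Delta$. So $j\le q(S,T)+\Delta$. By Step~1, all but $o(n)$ of the edges at $S\cup T$ therefore join $S$ to $T$.

Consider any partition $V(F)=S\cup T\cup U_1\cup U_2$ whose parts hold fractions $\alpha_1,\dots,\alpha_4$ of the half-edges. By Stirling's formula, the probability that all but $o(n)$ edges join $S$ to $T$ or lie inside $U_1$ or inside $U_2$ is at most $e^{o(n)}\prod_i\alpha_i^{\alpha_iM/2}$. The sum of this over all partitions with given $\alpha_i$ is at most
\[
e^{o(n)}\prod_v\sum_i\alpha_i^{d(v)/2}.
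\]
This is exponentially small if $\max_i\alpha_i$ is bounded away from $1$. The event also forces $\alpha_1=\alpha_2+o(1)$. So a.a.s., in every such partition, $U_1$ or $U_2$ holds all but $o(n)$ half-edges. It follows that one component $Q_0$ of $F-S-T$ holds all but $o(n)$ half-edges of $F$.

\paragraph{Step 3: there is no small barrier.}
Let $Y$ be the union of the other components, and $q'$ their number. Let $H$ be the graph on $S\cup T\cup Y$ formed by the $S$--$T$ edges and all edges that meet $Y$. It has $o(n)$ edges. Since $\delta\le-2$,
\[
e(S,T)+q'>s(S)+g(T).
\]
Both sides are additive over the components of $H$. Pass to a component in which the inequality holds, and keep the same notation. Put $\chi=e(H)-|H|$.

If $S\cup T$ is now empty, then $H$ is a component of $F$ and is not a cycle. So $\chi\ge1$, and at most $2\chi$ vertices have degree more than $2$. Otherwise $e(Y,S\cup T)\ge q'$, and
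\[
\chi\ge1+\big[s(S)+g(T)-|S|-|T|\big]+\big[e(Y)-|Y|\big]+\big[e(Y,S\cup T)-q'\big],
\]
with all three brackets nonnegative. The connected graph $H$ has $q'$ disjoint cycles, so $q'\le\chi+1$. Hence $e(Y,S\cup T)\le2\chi$ and $\sum_{v\in Y}(d(v)-2)\le4\chi$.

Call a vertex of the $2$-core of $H$ \emph{special} if it is of one of the following kinds:
\begin{itemize}
\item it has degree at least $3$ in the $2$-core, or lies in $Y$ and has $d(v)\ge3$;
\item it lies in $S$ and has $s\ge2$, or lies in $T$ and has $g\ge2$;
\item it lies in $S\cup T$ and has a neighbour in $Y$.
\end{itemize}
There are $r$ special vertices, where $1\le r\le9\chi$. The $2$-core consists of $r+\chi$ paths, possibly closed, between them. The inner vertices of each path lie all in $S\cup T$, or all in $Y$, where they have state $(1,1)$. In either case they alternately have $s=1$ and $g=1$.

We bound the expected number of such structures with $o(n)$ edges. Each edge contributes a factor $(1+o(1))/M$. By~\eqref{e:sums}, an inner vertex together with one edge contributes $\pi(y)/\bp+o(1)$ or $\pi(x)/\bp+o(1)$, alternately. By~\eqref{e:lc}, the sum over all lengths and choices of a path between two given half-edges is $O(1/n)$. Choose the special vertices, the half-edges used at them, and a pairing of these half-edges. The expectation is at most
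\[
\frac1{r!}\Big(\sum_v2^{d(v)}\Big)^r\big(2(r+\chi)\big)^{r+\chi}\Big(\frac{O(1)}n\Big)^{r+\chi}\le\Big(\frac{O(\chi)}n\Big)^\chi.
\]
The sum over $r\le9\chi$ and $1\le\chi=o(n)$ is $o(1)$. So a.a.s.\ no such structure exists, and the lemma follows.\qed

\section{Proof of Theorem~\ref{t:large}}\label{s:large}

We begin with a quantitative form of the argument of Janson and Luczak~\cite{JL}.

\begin{lemma}\label{l:peel}
Take the configuration model with any degree sequence and $M$ half-edges. Delete a given set $U$ of vertices, and let $H$ be the $k$-core of the rest. Let $X_v(p)\sim\mathrm{Bin}(d(v),p)$ and $\xi\ge10k$. With probability at least $1-CM^2\exp(-\xi^2/(Ck^2M))$ there is $p\in[0,1]$ such that:
\begin{itemize}
\item $2e(H)$ is within $\xi$ of both $Mp^2$ and $\sum_{v\notin U}\ex\big[X_v(p)\mathbf 1_{X_v(p)\ge k}\big]$;
\item for each $j\ge k$, the number of vertices of degree $j$ in $H$ is within $\xi$ of $\sum_{v\notin U}\pr(X_v(p)=j)$.
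\end{itemize}
\end{lemma}

\begin{proof}
Give the half-edges independent uniform marks in $[0,1]$. Call a vertex light if it lies in $U$ or has fewer than $k$ unpaired half-edges. Repeatedly take an unpaired half-edge of a light vertex, and pair it with the other unpaired half-edge of largest mark. When this is no longer possible, the unpaired half-edges are those of $H$. Complete the pairing by the same rule, taking arbitrary half-edges. The resulting pairing is uniform.

The mark $p_i$ used in step $i$ satisfies $p_i^2=\prod_{l\le i}u_l^{1/(M/2-l+1/2)}$, where the $u_l$ are independent and uniform. So $p_i^2$ can be coupled, for all $i$ at once, to lie between the $i$th largest of $M/2-1$ uniform variables and the $i$th largest of $M/2$ uniform variables. By Hoeffding's inequality, $|Mp_i^2-(M-2i)|\le\xi$ for all $i$ with the required probability.

Let $p$ be the last mark used before $H$ is reached, or $p=1$ if there is none. A vertex $v\notin U$ lies in $H$ exactly when at least $k$ of its marks are below $p$, and their number is then its degree in $H$. For fixed $p$, consider the number of half-edges counted in this way, and the number of $v\notin U$ with at least $j$ marks below $p$. Both are monotone in $p$, and both change by at most $k$ when one mark changes. Their means change by at most $k$ between consecutive multiples of $1/M$. The bounded differences inequality and a union bound over these multiples and over $j$ finish the proof.
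\end{proof}

From now on $k$ is large and $\mu=\mu_k$. Put
\[
\psi(p)=p-\frac{f_{k-1}(\mu p)}{f_{k-1}(\mu)}=p\Big(1-\frac{c_k}{h_k(\mu p)}\Big),\qquad \phi(p)=\psi(p)+\frac{p^{k-1}}{k-1}.
\]
Then $\psi(1)=\psi'(1)=0$, and $\psi(p)/p$ decreases on $(0,1]$. For $0\le 1-p\le k^{-0.6}$, \eqref{e:crit} gives
\[
\psi''(p)=\frac{\mu^2\pi_{k-2}(\mu p)}{f_{k-1}(\mu)}\Big(1-\frac{k-2}{\mu p}\Big)=(1+o_k(1))\sqrt{k\log k}.
\]
Use $\psi$ when $p\le1-1/k$ and the second term of $\phi$ otherwise. This gives the first of the bounds
\begin{equation}\label{e:phi}
\phi(p)\ge pk^{-2}\quad(0\le p\le1),\qquad \phi(p)\le2/k\quad(1-k^{-0.9}\le p\le1).
\end{equation}
The second follows from the estimate of $\psi''$.

Call a vertex set $E$ \emph{stable} if it induces minimum degree at least $k$ and $|E|>k^{-3}n$. We show that a stable set contains many tight vertices. If it misses many vertices, we show that it contains few vertices of small slack. We then prove that these two facts are incompatible.

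\begin{lemma}\label{l:tight}
A.a.s.\ every stable set $E$ satisfies $|E\cap W|\ge k^{-20}n$.
\end{lemma}

\begin{proof}
Fix $E_0\subseteq W$ with $|E_0|<k^{-20}n$. Apply Lemma~\ref{l:peel} with $U=W\setminus E_0$ and $\xi=k^{-5}n$. By~\eqref{e:crit},
\[
\sum_{v\notin W}\ex\big[X_v(p)\mathbf 1_{X_v(p)\ge k}\big]=Mp(p-\phi(p))+o(n).
\]
Hence $Mp\phi(p)\le2\xi+k|E_0|+o(n)\le3\xi$. By~\eqref{e:phi}, $2e(H)\le Mp^2+\xi\le4k^{-3}n$, so $H$ contains no stable set. The failure probability is at most $\exp(-k^{-13}n/C)$, and there are at most $\exp(k^{-19}n)$ choices of $E_0$.
\end{proof}

Put $u=n/k$ and $t=3\cdot10^4\log k$.

\begin{lemma}\label{l:low}
A.a.s., for every stable set $E$ that misses at least $500tu$ vertices, every $A\subseteq E\cap L_t$ satisfies $e(A)\le4|A|$.
\end{lemma}

\begin{proof}
Fix disjoint sets $A,B$ with $|A|\le n/100$ and $|B|\ge yu$. Expose the partners of the half-edges of $A$ one at a time. There are at least $k|A|/2$ exposures. While at most $y|A|/5$ have landed in $B$, the next does so with probability at least $0.9y/k$. By Chernoff's bound,
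\begin{equation}\label{e:AB}
\pr\big(e(A,B)\le y|A|/5\big)\le e^{-y|A|/20}.
\end{equation}
The event in~\eqref{e:AB} holds whenever $A\subseteq E\cap L_{y/5}$ and $B\cap E=\emptyset$. We use this three times, with~\eqref{e:deg} and a union bound.
\begin{enumerate}
\item Take $y=500t$, $|A|=50u\log k$, and any $yu$ missed vertices as $B$. There are at most $(ek)^{yu}$ pairs $(A,B)$, and~\eqref{e:AB} is $k^{-2.5yu}$. So $|E\cap L_{100t}|\le50u\log k$.
\item Take $y=50t$, $|A|=100u$ and $B=L_{100t}\setminus E$. There are at most $3^{|L_{100t}|}\le e^{3yu}$ pairs, and~\eqref{e:AB} is $e^{-5yu}$. So $|E\cap L_{10t}|\le100u$.
\item Take $y=5t$, $|A|=u/\sqrt t$ and $B=L_{10t}\setminus E$. There are at most $t^{Cu}$ pairs, and~\eqref{e:AB} is $e^{-u\sqrt t/4}$. So $|E\cap L_t|\le u/\sqrt t$.
\end{enumerate}
Degrees in $L_t$ are at most $2k$. So for $a\le u/\sqrt t$, the expected number of $a$-subsets of $L_t$ spanning at least $4a$ edges is at most
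\[
\Big(\frac{3tu}a\Big)^a\binom{2k^2a^2}{4a}\Big(\frac2M\Big)^{4a}\le\Big(\frac{3tu}a\Big)^a\Big(\frac{3a}u\Big)^{4a}\le\Big(\frac{243a}u\Big)^a.
\]
The sum over $a$ is $o(1)$.
\end{proof}

Now peel the graph, starting with its tight vertices. Let $V_0$ be the vertex set, $V_1=V_0\setminus W$, and $V_{i+1}=\{v\in V_i:d_{V_i}(v)\ge k\}$ for $i\ge1$. The \emph{rank} $\rho(v)$ is the largest $i$ with $v\in V_i$, possibly infinite.

Apply the same rule to $\T$. For a non-root vertex $w$, let $\rho^*(w)\ge\rho(w)$ be the rank it would have if its parent were never removed, and put $p_i=\pr(\rho^*(w)\ge i)$. We have $\rho^*(w)\ge i+1$ exactly when $w$ has at least $k$ children and at least $k-1$ of them have $\rho^*\ge i$. So $p_0=1$ and $p_{i+1}=p_i-\phi(p_i)$. Put $\omega_i=k(1-p_i)$. By~\eqref{e:phi} there is $J=J(k)$ with
\[
1400\log k\le\omega_J\le1400\log k+2,\qquad 0<\omega_{i+1}-\omega_i\le2\quad(i<J).
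\]
For $j\le J$ and $\rho(v)<j$, put $g_j(v)=k-d_{V_j}(v)\ge0$, and define recursively
\[
Z_j(v)=\exp\Big(\frac{\omega_j-\omega_{\rho(v)}}2-g_j(v)-3\Big)\prod_{w\sim v:\ \rho(v)<\rho(w)<j}\big(1+Z_j(w)\big).
\]
The product has at most $k$ factors, so $Z_j(v)$ is a bounded function of a ball of bounded radius about $v$.

\begin{lemma}\label{l:Z}
A.a.s.\ $\sum_{v\in W}Z_j(v)\le|W|$ for all $1\le j\le J$, and the vertices outside $V_J\cup L_t$ have total degree at most $k^{-98}n$.
\end{lemma}

\begin{proof}
By local convergence we may work in $\T$. Let $v$ be a tight root, with $i=0$. Alternatively, let $v$ be a vertex whose parent is removed at a given rank $i_0<i$, and whose subtree is conditioned on $\rho^*(v)\ge i_0$. We prove by downward induction on $i<j$ that $\ex[Z_j(v)\mid\rho(v)=i]\le e^{-3}$.

Until $v$ is removed, its children behave as if it never were. So the conditioning depends only on the values $\min(\rho^*(w),i)$ for the children $w$. Given these values, $v$ has some number $m\le k$ of neighbours in $V_i$. They are all children, and their subtrees are independent and conditioned only on $\rho^*\ge i$. Each of them has rank less than $j$ with probability at least $q=p_i-p_j=(\omega_j-\omega_i)/k$.

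Write $Z_j(v)=e^{kq/2-3}e^{-(k-m)}\prod_w\zeta(w)$, the product being over these $m$ children. Here $\zeta(w)=1$ if $\rho(w)\ge j$, $\zeta(w)=e^{-1}$ if $\rho(w)=i$, and $\zeta(w)=e^{-1}(1+Z_j(w))$ otherwise. As $e^{-1}(1+e^{-3})<0.4$, induction gives $\ex\zeta(w)\le1-0.6q$. Also $e^{-1}\le1-0.6q$. So the expectation of $Z_j(v)$ is at most $e^{kq/2-3}(1-0.6q)^k\le e^{-3}$.

A root outside $V_J\cup L_t$ has more than $t$ children with $\rho^*<J$. Before the conditioning on degree at least $k$, the number of such children is Poisson with mean $\mu(1-p_J)\le t/10$. So this event has probability less than $k^{-100}$, and~\eqref{e:di} gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:large}]
Assume the conclusions of Lemmas~\ref{l:tight}--\ref{l:Z}, and suppose a stable set $E$ misses at least $500tu$ vertices. Put $r=|E\cap W|\ge k^{-20}n$. For $1\le j\le J$ put
\[
A_j=E\setminus V_j,\qquad I_j=\sum_{v\in A_j}(\omega_j-\omega_{\rho(v)})\ge r\omega_j.
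\]
By Lemmas~\ref{l:low} and~\ref{l:Z}, $e(A_j)\le4|A_j|+k^{-98}n\le5|A_j|$. Each $v\in A_j$ has at least $k$ neighbours in $E$, so $g_j(v)\le d_{A_j}(v)$. Thus $g_j(A_j)\le10|A_j|$.

A vertex of $A_j\setminus W$ has fewer than $k$ neighbours of equal or larger rank, so it has a neighbour in $E$ of smaller rank. Hence $A_j$ is spanned by a forest rooted at $E\cap W$ along which ranks increase. Expanding $Z_j$ along this forest, and then using the AM--GM inequality, we get
\[
\exp\big(I_j/2-13|A_j|\big)\le\prod_{v\in E\cap W}Z_j(v)\le(|W|/r)^r\le k^{20r}.
\]
If $\omega_j\ge80\log k$, then $20r\log k\le I_j/4$, and so $|A_j|\ge I_j/52$. For such $j<J$,
\[
I_{j+1}\ge I_j+(\omega_{j+1}-\omega_j)|A_j|\ge I_j\,e^{(\omega_{j+1}-\omega_j)/60}.
\]
It follows that $I_J\ge r\exp((1320\log k-2)/60)>kn$. This is impossible, as $I_J\le\omega_Jn$.
\end{proof}

\section{Proof of Theorem~\ref{t:hit}}\label{s:hit}

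Let $k$ be large, and put $\mu=\mu_k$, $\ell=\lceil k^{0.9}\rceil$ and $h=k-\ell$. By Theorem~\ref{t:PSW} and Lemma~\ref{l:core}, a.a.s.\ $K$ is contained in the core of $G_{m^+}$ and both have $\mu$-typical degree sequences. They then differ in $O(n^{6/7})$ vertices and edges, so $K$ also converges locally to $\T$.

\begin{lemma}\label{l:factor}
A.a.s.\ the following holds. Let $F$ be an induced subgraph of $G_{\tau_k}$ on at least $0.99n$ vertices. Write its degrees as $g+s'$, with integers $\ell\le g\le k$ and $s'\ge1$. Suppose that $s'(V(F))$ is even, that at most $k^{-1/2}n$ vertices have $s'\le k^{1/3}$, and that
\[
\sum_v(k-g(v))\le3n,\qquad\sum_v|s'(v)-(\mu-k)|\le(\mu-k)n/10.
\]
Then $F$ has a $g$-factor.
\end{lemma}

\begin{proof}
We may couple so that a.a.s.\ $\G(n,k/n)\subseteq G_{\tau_k}\subseteq\G(n,1.01k/n)$. Put $a=k^{0.85}$. A.a.s.\ the following hold in $G_{\tau_k}$ for all disjoint sets $S,X$.
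\begin{itemize}
\item[(i)] $e(X)\le a|X|$ if $|X|\le k^{-1/5}n$.
\item[(ii)] $\sum_{v\notin X}\max(d_X(v)-1,0)\le a|X|$ if $|X|\le k^{-1.3}n$.
\item[(iii)] $e(S,X)\le1.02k|S||X|/n+C|S|\log(en/|S|)+C|X|\log(en/|X|)$.
\item[(iv)] $e(S,X)>0$ if $|S|,|X|\ge k^{-1/2}n$.
\end{itemize}
Each is a union bound. In (i), a given set fails with probability at most $(2(|X|/n)^{1/4})^{a|X|}$. Part (iii) follows from Chernoff's bound. In (iv), a given pair fails with probability at most $e^{-n}$, and there are at most $e^{n/2}$ pairs of the smallest size. For (ii), put $\lambda=1.01k|X|/n$. The variables $d_X(v)$ are independent, and $\ex\,\lambda^{-\max(d_X(v)-1,0)/2}\le1+\lambda^{3/2}$. So a given set fails with probability at most $(e^2\sqrt\lambda)^{a|X|}$, and there are at most $\lambda^{-5|X|}$ sets of its size.

By parity it suffices to show that $\delta(S,T)\ge-1$ for all disjoint $S,T$. Note that $q(S,T)\le n$.

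If $|S|>0.9n$, then $e(S,T)\le g(T)+s'(T)$ and $s'(S)-s'(T)\ge0.7(\mu-k)n\ge n$, so $\delta\ge0$.

If $k^{-1/5}n\le|S|\le0.9n$, then $s'(S)\ge k^{1/10}n$. Also (iii) gives $e(S,T)\le k|T|+Cn\le g(T)+Cn$, so again $\delta\ge0$.

Now let $|S|<k^{-1/5}n$. We claim that every $X\subseteq V(F)\setminus S$ satisfies
\begin{equation}\label{e:SX}
e(S,X)\le s'(S)+a|X|.
\end{equation}
For $|X|\le k^{-1.3}n$ this follows from (ii). For larger $X$ it follows from (iii), since
\[
C|S|\log(en/|S|)\le C(|S|+k^{-1/2}n)\log k\le s'(S)+2Ck^{0.8}|X|\log k.
\]
If $|T|\ge k^{-1/2}n$, then $q(S,T)\le k^{1/2}|T|$, and~\eqref{e:SX} with $X=T$ gives $\delta\ge0$.

Otherwise let $Y$ be the union of all components of $F-S-T$ except a largest one. By (iv), $|Y|<k^{-1/2}n$. Put $X=T\cup Y$. By (i), $e(S,Y)\ge\ell|Y|-2a|X|$. So~\eqref{e:SX} gives
\[
e(S,T)\le s'(S)+3a(|T|+|Y|)-\ell|Y|\le s'(S)+g(T)-|Y|.
\]
As $q(S,T)\le|Y|+1$, we obtain $\delta\ge-1$.
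\end{proof}

A \emph{cluster} is a component of the subgraph induced by $W$. For $v\notin W$, let $r(v)$ be the largest $r\ge1$ such that at least $h$ edges join $v$ to clusters with at least $r$ vertices. Put $r(v)=0$ if there is no such $r$. A cluster is \emph{selected} if it is adjacent to some $v$ with $r(v)$ at least its size. Thus each $v\notin W$ has fewer than $h$ edges to unselected clusters.

Let $\Gamma$ be the multigraph obtained by deleting the unselected clusters and contracting each selected cluster to a single node, discarding its inner edges. The other nodes of $\Gamma$ are the non-tight vertices, and we call them \emph{plain}. No two cluster nodes are adjacent.

\begin{lemma}\label{l:cluster}
There is $\beta_k=e^{o_k(k)}/k!$ such that a.a.s.\ the selected clusters of $K$ have at most $\beta_kn$ vertices in total, and every set of $x\le k^{-100}n$ nodes of $\Gamma$ spans at most $13x/12$ edges.
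\end{lemma}

\begin{proof}
There are $O(n^{2/3})$ values of $m$ in $[m^-,m^+]$. So it suffices to prove the statement, with failure probability $O(n^{-0.9})$, for the configuration model with a $\mu$-typical degree sequence.

\emph{Cluster sizes.} Let $w_j$ be the number of vertices in clusters of size at least $j$. For $j\le n^{1/12}$, explore the cluster of a tight vertex until $j$ vertices are found or it is exhausted. This exposes at most $kj$ pairs. By~\eqref{e:deg}, each finds a new tight vertex with probability at most $1/(k-1)+O(n^{-1/7})$. Outside an event of probability $O(jn^{-1/7})=o(j^{-1/2})$, the exploration is therefore dominated by two Galton--Watson trees with offspring distribution $\mathrm{Bin}(k-1,1/(k-1))$.

By the hitting time formula, such a tree has exactly $i$ vertices with probability
\[
i^{-1}\pr\big(\mathrm{Bin}(i(k-1),1/(k-1))=i-1\big)\le Ci^{-3/2}.
\]
Hence $\ex w_j\le Cj^{-1/2}|W|$. Switching two pairs changes $w_j$ by at most $8j$. By Azuma's inequality for pairings (see~\cite[Theorem 2.19]{W}), with probability $1-O(1/n)$ we have $w_j\le\ex w_j+n^{2/3}$ for all $j\le n^{1/12}$. By monotonicity,
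\begin{equation}\label{e:w}
w_j\le\min(1,Cj^{-1/24})|W|\qquad(1\le j\le n).
\end{equation}

\emph{Selected clusters.} Condition on the pairs inside $W$, and assume~\eqref{e:w}. Any $i\le n$ given further pairs are all present with probability at most
\begin{equation}\label{e:pairs}
(M-2k|W|-2i)^{-i}\le\big((1+C/k)/M\big)^i.
\end{equation}
Let $Y_j$ be the number of vertices with $r(v)\ge j$. For $y\le n/k$ we get $\ex\binom{Y_j}y\le\lambda_j^y/y!$, where
\[
\lambda_j=\sum_v\binom{d(v)}h\Big(\frac{(1+C/k)kw_j}M\Big)^h\le Cn\frac{(\mu/k)^h}{h!}\min(1,Cj^{-1/24})^h\le\beta nj^{-4000}
\]
for some $\beta=e^{o_k(k)}/k!$. Let $y$ be the least integer greater than $e^2\beta nj^{-1000}$. Then $\pr(Y_j\ge y)\le\min(e^{-y},\lambda_j)$. Use the first bound if $j^{1000}\le n^{0.9}$ and the second otherwise. With probability $1-O(1/n)$, it follows that the $i$th largest value of $r(v)$ satisfies
\[
r_{(i)}\le(e^2\beta n/i)^{1/1000}\quad\text{for all }i.
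\]
In particular $r_{(i)}=0$ for $i>e^2\beta n$.

The clusters selected because of $v$ have total size at most $d(v)r(v)$. So any $x$ selected clusters have total size at most $\sum_{i\le x}d_{(i)}r_{(i)}$. By~\eqref{e:di}, the total size of all of them is at most $Ck\beta n\log(1/\beta)$, which proves the first claim. In the same way, any $x$ nodes of $\Gamma$ carry at most $N_x=k^3x(n/x)^{1/500}$ half-edges.

\emph{Sparsity.} Consider all sets of $x$ clusters or non-tight vertices that carry at most $N_x$ half-edges, whether or not the clusters are selected. This family is determined by the conditioning. Put $i=\lfloor13x/12\rfloor+1$, so that $i\le13(i-x)$. By~\eqref{e:pairs}, the expected number of these sets spanning at least $i$ edges, not counting edges inside clusters, is at most
\[
\binom nx\binom{N_x^2}i\Big(\frac2M\Big)^i\le\Big(\frac xn\Big)^{i-x}\Big(k^6\Big(\frac nx\Big)^{1/250}\Big)^i\le\Big(k^{78}\Big(\frac xn\Big)^{0.948}\Big)^{\lfloor x/12\rfloor+1}.
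\]
The sum over $x\le k^{-100}n$ is $O(n^{-0.9})$.
\end{proof}

The next lemma provides vertices that can be discarded freely.

\begin{lemma}\label{l:D}
A.a.s.\ $K$ contains a set $D^*$ of $n(\log k)/(400k)$ non-tight vertices such that every vertex $w$ with a neighbour in $D^*$ has $s(w)\ge4$ and $d_{D^*}(w)\le s(w)/2$.
\end{lemma}

\begin{proof}
Let $t=\lfloor\frac13\log k\rfloor$ and $\vartheta=t/(100k)$. Call a vertex low if its slack is at most $t$. A non-root vertex of $\T$ is low with probability $a=(1+o_k(1))t/k$. Mark the vertices independently with probability $q=\vartheta(1-a)^{1-k}<1$. A candidate is a marked vertex with no low neighbour. Let $D^*$ consist of the candidates that are not low and each of whose neighbours $w$ is adjacent to at most $s(w)/2$ candidates.

In $\T$, a non-root vertex is marked and has no low child with probability at most $\vartheta$. A child of the root with slack $s>t$ has at most $(k+s)\vartheta\le s/50$ such children on average. So it has at least $s/3$ of them with probability at most $e^{-s/2}$. A child has slack $s$ with probability at most $(\mu/k)^s/(k-1)$. Summing over $s>t$, a child is low or fails in this way with probability $a+o_k(1/k)$.

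The degree of the root lies in $(k+t,k+k^{0.6}]$ with probability $1-o_k(1)$. So the root lies in $D^*$ with probability at least
\[
(1-o_k(1))\,q\,\big(1-a-o_k(1/k)\big)^{k+k^{0.6}}=(1-o_k(1))\vartheta.
\]
By local convergence, a.a.s.\ some marking of $K$ gives $|D^*|\ge(1-o_k(1))\vartheta n$. Take a subset of the required size.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:hit}]
Assume the conclusions of the three lemmas. We label the edges of $\Gamma$ with $0$ and $1$. A cluster node is \emph{satisfied} if all its edges have the same label. A plain node $v$ is satisfied if exactly $s(v)$ of its edges have label $0$. The degree of a plain node $v$ in $\Gamma$ exceeds $s(v)+\ell$. So any labelling of at most two of its edges, not both with $0$, extends to one that satisfies it.

\emph{Closing up the selected clusters.} Let $R_0$ be the set of cluster nodes, and start with $R=R_0$. Suppose some path or cycle leaves $R$, passes through one, two or three nodes outside $R$, and returns to $R$. Add those nodes to $R$, and repeat. After $j$ additions involving $a\le3j$ nodes, $R$ spans at least $a+j$ edges. Lemma~\ref{l:cluster} gives $a+j\le\frac{13}{12}(|R_0|+a)$, so $j\le\frac{13}9|R_0|$. The process therefore stops with $|R|\le6|R_0|\le k^{-100}n$.

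\emph{Satisfying $R$.} We show by induction that for each $X\subseteq R$, the edges meeting $X$ can be labelled so that all nodes of $X$ are satisfied. If a node has degree at most one in $\Gamma[X]$, remove it, apply induction, and extend the labelling.

Otherwise, since $e(X)\le13|X|/12$, at most $|X|/6$ nodes have degree at least $3$ in $\Gamma[X]$, and their degrees sum to at most $|X|/2$. The nodes of degree $2$ then contain a cycle or a path on four nodes. Among them we find a set $X'$ of one of two kinds: two adjacent plain nodes, or a cluster node together with its neighbours in $X$. Apply induction to $X\setminus X'$. Give label $1$ to all edges inside $X'$, and to all edges at the cluster node if there is one. Each plain node of $X'$ now has at most two labelled edges, one of them labelled $1$, and its unlabelled edges leave $X$. So the labelling extends.

Fix such a labelling for $X=R$. Let $D_0$ be the union of the clusters whose edges have label $0$. Then $|D_0|\le\beta_kn$.

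\emph{The rest of the graph.} By the choice of $R$, a node outside $R$ has at most one edge to $R$. If this edge has label $0$ and the node has slack $1$, call the node \emph{forced}, and give its other edges label $1$. Again by the choice of $R$, every unforced node outside $R$ now has at most one labelled edge.

Remove from $D^*$ the vertices in or adjacent to $R$. There are at most $k^{-90}n$ of these, by~\eqref{e:di}, so at least $n(\log k)/(500k)$ vertices remain. Given $j$ as in the theorem, choose a set $D$ of $j-|D_0|$ of the remaining vertices, and give all their edges label $0$. No tight or forced vertex has a neighbour in $D$, so this is consistent.

Let $F$ be the subgraph of $K$ induced by the unforced nodes outside $R\cup D$. For $v\in V(F)$, let $s'(v)$ be $s(v)$ minus the number of edges at $v$ with label $0$, and put $g=d_F-s'$. Then $s'(v)\ge\max(1,s(v)/2-1)$. Also $k-g(v)$ counts the edges at $v$ that have label $1$ or lead to unselected clusters. So $\ell\le g\le k$ and $\sum_v(k-g(v))\le k|W|+n\le3n$.

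By~\eqref{e:deg}, $|F|\ge0.99n$, and at most $Ck^{-2/3}n$ vertices have $s'\le k^{1/3}$. Further, $\sum_v|s(v)-(\mu-k)|\le2\sqrt k\,n$, and $\sum_v(s(v)-s'(v))\le Cn\log^2k$ by~\eqref{e:di}. Finally
\[
s'(V(F))\equiv g(V(F))\equiv k(|K|-j)\equiv0\pmod2.
\]
So $F$ has a $g$-factor by Lemma~\ref{l:factor}. Add to it the edges with label $1$ and all edges that meet $W\setminus D_0$. The result is a $k$-regular graph on $V(K)\setminus(D_0\cup D)$.
\end{proof}

\section{Proofs of Theorems~\ref{t:main1} and~\ref{t:main2}}\label{s:main}

We first prove Lemma~\ref{l:core}. We use the following fact~\cite[Lemma 5.1]{G}: for an absolute constant $\eps_0>0$, a.a.s.\ $\G(n,3k/n)$ has no nonempty subgraph of minimum degree at least $k$ on at most $\eps_0n$ vertices.

\begin{proof}[Proof of Lemma~\ref{l:core}]
By Chebyshev's inequality, a.a.s.\ $\sum_v2^{d(v)}=O(n)$ in $\G(n,3k/n)$. All the graphs in the lemma can a.a.s.\ be coupled inside this graph. So they satisfy the same bound, and their cores are empty or have at least $\eps_0n$ vertices.

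Fix $m\le3kn/2$ and put $c'=2m/n$. By Azuma's inequality, with probability $1-O(n^{-2})$ the graph $G_m$ has $n\pi_j(c')+O(n^{0.6})$ vertices of degree $j$, uniformly in $j$. Condition on such a degree sequence with $\sum_v2^{d(v)}=O(n)$. Apply Lemma~\ref{l:peel} with $U=\emptyset$ and $\xi=n^{0.6}$, and put $x=c'p$. With probability $1-O(n^{-2})$, the core has $n\pi_j(x)+O(n^{0.61})$ vertices of degree $j$ for each $j\ge k$, and
\[
x^2/c'=xf_{k-1}(x)+O(n^{-1/3}).
\]
If the core has at least $\eps_0n$ vertices, then $x$ is bounded away from $0$, so $h_k(x)=c'+O(n^{-1/3})$.

For $m\in[m^-,m^+]$ this gives $x=\mu_k+O(n^{-1/6})$, since $h_k''(\mu_k)>0$. A union bound over $m$ proves the second claim. For the first, condition on the number of edges, which is a.a.s.\ $cn/2+O(n^{0.6})$. Then $x$ is within $O(n^{-1/3})$ of one of the two roots of $h_k=c$, and Theorem~\ref{t:PSW} shows that this root is $\mu$.
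\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main1}]
Letzter's theorem~\cite{L} states the following for $k\ge3$ and every fixed $\eta>0$. The graph $\G(n,p)$ a.a.s.\ has a $k$-regular subgraph if $p>(1+\eta)p^*(n,k)$, and a.a.s.\ has none if $p<(1-\eta)p^*(n,k)$.

Take $c'\in(c_k,c)$ close to $c_k$. By Lemma~\ref{l:core} and Theorem~\ref{t:exist}, $\G(n,c'/n)$ has a $k$-regular subgraph with probability $\Omega(1)$. Hence $\limsup np^*(n,k)\le c'<c$, and $\G(n,c/n)$ has one a.a.s. The remaining statements follow from Theorem~\ref{t:PSW} and the standard coupling of $\G(n,p)$ with $(G_m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main2}]
Theorem~\ref{t:hit} shows that a.a.s.\ $m_k=\tau_k$. As $|K|=(1-o_k(1))n$, it also gives the upper bound on $\sigma$ and the lower bound on $\eps$.

A.a.s.\ every $k$-regular subgraph of $K$ is a subgraph of the core of $G_{m^+}$ and has at least $\eps_0n>k^{-3}n$ vertices. Theorem~\ref{t:large}, applied to that core, gives the upper bound on $\eps$.

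For the lower bound on $\sigma$ we use the obstruction from~\cite{G}. Suppose $v$ has at least $k+1$ tight neighbours. A $k$-regular subgraph uses every edge at each tight vertex it contains, so it misses $v$ or one of these neighbours. By local convergence and~\eqref{e:crit}, a.a.s.\ the number of such vertices $v$ is
\[
nf_{k+1}\Big(\frac{\mu_k}{k-1}\Big)+o(n)\ge\frac{n}{3(k+1)!}.
\]
Each missed vertex accounts for at most $k$ of them. Hence $\sigma\ge1/(3(k+2)!)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ac} D. Achlioptas, Lower bounds for random 3-SAT via differential equations, \emph{Theoret. Comput. Sci.} 265 (2001), 159--185.
\bibitem{An} M. Anastos, On a $k$-matching algorithm and finding $k$-factors in random graphs with minimum degree $k+1$ in linear time, arXiv:2107.03523.
\bibitem{BKV} B. Bollob\'as, J. H. Kim and J. Verstra\"ete, Regular subgraphs of random graphs, \emph{Random Structures Algorithms} 29 (2006), 1--13.
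\bibitem{CM} S. O. Chan and M. Molloy, $(k+1)$-cores have $k$-factors, \emph{Combin. Probab. Comput.} 21 (2012), 882--896.
\bibitem{G} P. Gao, The first $k$-regular subgraph is large, arXiv:1303.5139.
\bibitem{H} R. van der Hofstad, \emph{Random Graphs and Complex Networks}, Vol.~2, Cambridge University Press, 2024.
\bibitem{J} S. Janson, The probability that a random multigraph is simple, \emph{Combin. Probab. Comput.} 18 (2009), 205--225.
\bibitem{JL} S. Janson and M. Luczak, A simple solution to the $k$-core problem, \emph{Random Structures Algorithms} 30 (2007), 50--62.
\bibitem{KS} R. M. Karp and M. Sipser, Maximum matchings in sparse random graphs, \emph{Proc. 22nd FOCS} (1981), 364--375.
\bibitem{L} S. Letzter, The property of having a $k$-regular subgraph has a sharp threshold, \emph{Random Structures Algorithms} 42 (2013), 509--519.
\bibitem{MMP} D. Mitsche, M. Molloy and P. Pra\l at, $k$-regular subgraphs near the $k$-core threshold of a random graph, arXiv:1804.04173.
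\bibitem{PSW} B. Pittel, J. Spencer and N. Wormald, Sudden emergence of a giant $k$-core in a random graph, \emph{J. Combin. Theory Ser. B} 67 (1996), 111--151.
\bibitem{PVW} P. Pra\l at, J. Verstra\"ete and N. Wormald, On the threshold for $k$-regular subgraphs of random graphs, \emph{Combinatorica} 31 (2011), 565--581.
\bibitem{PW} M. Pretti and M. Weigt, Sudden emergence of $q$-regular subgraphs in random graphs, \emph{Europhys. Lett.} 75 (2006), 8--14.
\bibitem{T} W. T. Tutte, The factors of graphs, \emph{Canad. J. Math.} 4 (1952), 314--328.
\bibitem{W} N. Wormald, Models of random regular graphs, in \emph{Surveys in Combinatorics, 1999}, Cambridge University Press, 239--298.
\end{thebibliography}
\end{document}
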